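\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Div}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
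\numberwithin{equation}{section}

\begin{document}

\title{Condensation and the dual cascade for randomly forced two-dimensional flow with an inviscid range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kraichnan predicted that the energy of a stirred two-dimensional fluid travels to large scales and condenses in the gravest mode of the container. We prove this for the stochastic Navier--Stokes equations in almost every rectangular box with free-slip walls, when the viscosity acts only above an arbitrary fixed wavenumber. The nonlinearity is the full Euler nonlinearity. If the viscous cutoff lies above the forcing wavenumber, then the fraction of the mean energy and enstrophy carried by the first eigenfunction tends to one as the friction vanishes. Without friction, the same holds as time tends to infinity. Sending the cutoff to infinity gives the flux laws of the dual cascade, with no hypothesis on the solutions.

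Every eigenfunction below the cutoff is a steady flow in which energy could be stored. We show that all but the first are transversally unstable, through an instability caused by the viscosity itself, and we convert this instability into a drift condition.
\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}\label{sec:intro}

The aim of this paper is to prove that a randomly stirred two-dimensional fluid, whose viscosity acts only at high wavenumbers, sends its energy to the single largest mode of the container. This \emph{condensation}, and the dual cascade that feeds it, were predicted by Kraichnan \cite{Kr}.

Let $\cO=(0,\ell_1)\times(0,\ell_2)$, and let $e_1,e_2,\dots$ be the $L^2$-normalized Dirichlet eigenfunctions of $-\Delta$, with eigenvalues $\lambda_1\le\lambda_2\le\cdots$. Write $\omega^k=\ip{\omega}{e_k}$, and write $\|\cdot\|$ for the norm of $L^2(\cO)$. Fix $N\ge1$, let $\Pi$ be the orthogonal projection onto $X=\operatorname{span}\{e_1,\dots,e_N\}$, and put $\Pi^\perp=1-\Pi$. We study the vorticity equation with free-slip walls,
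\begin{equation}\label{eq:NS}
\mathrm d\omega_t+u_t\cdot\nabla\omega_t\dd t=\nu\Delta\Pi^\perp\omega_t\dd t-\alpha\Gamma\omega_t\dd t+\sum_{k\ge1}\sigma_ke_k\dd W^k_t .
\end{equation}
Here $u=(\partial_2,-\partial_1)(-\Delta)^{-1}\omega$, the $W^k$ are independent Brownian motions, $\nu>0$ and $\alpha\ge0$. The friction is given by $\Gamma e_k=\gamma_ke_k$, where $(\gamma_k)$ is any fixed bounded nonnegative sequence with $\gamma_1=1$. Examples are Ekman friction $\gamma_k=1$, hypofriction $\gamma_k=(\lambda_1/\lambda_k)^s$, and friction on $e_1$ alone. The injection rates of energy and enstrophy are
\[
\varepsilon=\sum_k\varepsilon_k,\qquad \eta=\sum_k\lambda_k\varepsilon_k,\qquad\text{where }\varepsilon_k=\frac{\sigma_k^2}{2\lambda_k}.
\]

\begin{assumption}\label{ass}
The number $(\ell_1/\ell_2)^2$ is irrational, $\eta<\infty$, and $\sigma_k\ne0$ for all $k$.
\end{assumption}

The first condition makes the spectrum simple. The last allows the force to be as small as we like outside a chosen band of wavenumbers. Let $E_1=|\omega^1|^2/(2\lambda_1)$ be the kinetic energy of the gravest mode, and set
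\[
\underline\varepsilon=\varepsilon-\frac{\eta-\lambda_1\varepsilon}{\lambda_{N+1}-\lambda_1}.
\]

\begin{theorem}\label{thm:main}
Let Assumption \ref{ass} hold, and let $N\ge1$ and $\nu>0$ be arbitrary.
\begin{itemize}
\item[(a)] There is $\alpha_0>0$ such that \eqref{eq:NS} has a stationary measure on $L^2(\cO)$ for every $\alpha\in(0,\alpha_0]$. Every such measure $\mu_\alpha$ satisfies $\int\|\omega\|^{2n}\dd\mu_\alpha\le C_n\alpha^{-n}$ for all integers $n\ge1$, with $C_n$ independent of $\alpha$.
\item[(b)] For any choice of stationary measures $\mu_\alpha$,
\[
\lim_{\alpha\to0}\alpha\int\|\omega-\omega^1e_1\|^2\dd\mu_\alpha=0,
\]
and all limit points of $2\alpha\int E_1\dd\mu_\alpha$ as $\alpha\to0$ lie in $[\underline\varepsilon,\varepsilon]$.
\item[(c)] If $\alpha=0$, then for every $\omega_0\in L^2(\cO)$,
\[
\lim_{t\to\infty}\frac1t\,\E\|\omega_t-\omega_t^1e_1\|^2=0,
\]
and all limit points of $t^{-1}\E E_1(\omega_t)$ as $t\to\infty$ lie in $[\underline\varepsilon,\varepsilon]$.
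\end{itemize}
\end{theorem}

We have $\underline\varepsilon>0$ exactly when $\lambda_{N+1}>\eta/\varepsilon$, that is, when the viscosity starts above the forcing wavenumber $\sqrt{\eta/\varepsilon}$. In that case (b) and (c) show that the share of $e_1$ in the mean energy, and in the mean enstrophy, tends to one.

Since $\underline\varepsilon\to\varepsilon$ as $N\to\infty$, the theorem also determines the fluxes. Let $\Pi_n$ be the projection onto the first $n$ modes. The mean fluxes of energy and enstrophy out of these modes are
\[
\Phi_E(n)=\int\ip{u\cdot\nabla\omega}{(-\Delta)^{-1}\Pi_n\omega}\dd\mu_\alpha,\qquad
\Phi_Z(n)=\int\ip{u\cdot\nabla\omega}{\Pi_n\omega}\dd\mu_\alpha .
\]
Extend the flow periodically by reflection in the walls, and put $\delta_hu=u(\cdot+h)-u$. Let $S_3(r)$ be the average of $|\delta_hu|^2\,\delta_hu\cdot h/r$ over space, over $|h|=r$, and over $\mu_\alpha$. Finally let $\mathcal J(s)=2\mathrm J_1(s)/s$, where $\mathrm J_1$ is the Bessel function.

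\begin{corollary}\label{cor:flux}
Let Assumption \ref{ass} hold. Let $\alpha\to0$ and then $N\to\infty$, with $\nu=\nu(N)>0$ arbitrary. Then for all $n\ge1$ and $r>0$,
\[
\Phi_E(n)\to-\sum_{k>n}\varepsilon_k,\qquad
\Phi_Z(n)\to\sum_{k\le n}\lambda_k\varepsilon_k-\lambda_1\varepsilon,
\]
\[
S_3(r)\to\frac{2r}{|\cO|}\Big(\varepsilon\mathcal J(r\sqrt{\lambda_1})-\sum_k\varepsilon_k\mathcal J(r\sqrt{\lambda_k})\Big),
\]
in the sense that $\lim_N\limsup_\alpha$ of the absolute difference is zero.
\end{corollary}

Suppose the force is concentrated at a scale much smaller than the box. Then the energy flux is close to $-\varepsilon$ at all lower wavenumbers, and the enstrophy flux is close to $\eta$ at all higher ones. Likewise, the limit of $|\cO|S_3(r)$ is close to $2\varepsilon r$ between the forcing scale and the box scale, and is asymptotic to $\frac14(\eta-\lambda_1\varepsilon)r^3$ as $r\to0$. These are the flux laws of the dual cascade.

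\subsection*{A heuristic selection mechanism for Theorem \ref{thm:main}}

At amplitude $R\gg1$ the Euler nonlinearity dominates. A solution can avoid strong dissipation only by staying near an Euler solution with values in $X$. These turn out to be the steady flows on the lines $\R e_1,\dots,\R e_N$. Each line is a possible condensate, and we must rule out all but the first.

The Euler flow conserves the quadratic form $\sum_k(1-\lambda_j/\lambda_k)|\omega^k|^2$, which vanishes on $\R e_j$. For $j\ge2$ this form has negative directions. Viscosity acts only on positive directions, so it decreases the form. Moreover, the linearized flow at $Re_j$ quickly passes every negative direction on to the viscous modes. Once the form is negative, it should therefore run away exponentially, and $\R e_j$ should be transversally unstable. This is true whether or not $e_j$ is unstable for the Euler equation.

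Two things obstruct this argument. First, the linearization has neutral directions inside $X$, coming from the steady flows with $\omega$ a nonlinear function of the stream function. The solution can drift far along them without dissipating. We therefore linearize around a nearby steady flow adapted to the solution, and replace the quadratic form by an energy--Casimir functional. Second, the noise must carry this functional below zero against a drift of size $R$, uniformly in $R$. For this we build a Lyapunov function from an unstable eigenfunction.

\subsection*{Plan for the paper}

Section \ref{sec:outline} states a lower bound on the dissipation away from $\R e_1$ and deduces the results above from it. Section \ref{sec:steady} reduces this bound to an instability estimate near a steady flow. That estimate is proved in Sections \ref{sec:instab} and \ref{sec:lyap}. Appendix \ref{app:alg} contains the algebraic facts we need about the nonlinearity.

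\subsection*{Discussion}

The balances of energy and enstrophy show that little energy is dissipated at high wavenumbers. They do not show that energy moves to large scales, since the friction could remove it where it is injected. This does happen when the force acts on a single mode $e_j$ with $2\le j\le N$ and $\gamma_j>0$. There is then a Gaussian stationary measure on $\R e_j$, and all its fluxes vanish. By Theorem \ref{thm:main}, an arbitrarily weak force on the other modes changes the limit $\alpha\to0$ completely.

\begin{remark}
The dissipation in \eqref{eq:NS} is a spectral viscosity, of the kind used in numerical analysis \cite{Ta}. It makes the usual picture of an inviscid inertial range exact. The proof needs this, and it needs $\alpha\to0$ to be taken before $N\to\infty$. We prove nothing about the inviscid limit with the ordinary Laplacian, and we obtain no rates. The square box and the torus are not covered, because they carry larger families of steady flows with finitely many modes.
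\end{remark}

\subsection*{Relation to prior work}

Condensation is well documented in experiments and simulations \cite{So,SY}. The closest rigorous result we know is due to Sznitman and Widmayer \cite{SW1,SW2}. They treat a finite-dimensional Galerkin model with an added random stirring that conserves energy and enstrophy. In the inviscid limit they obtain an effective diffusion for these two quantities, and a quantitative condensation bound for it. Theorem \ref{thm:main} concerns a different limit. It applies to the untruncated nonlinearity with additive noise only, and it gives complete condensation for every cutoff above the forcing wavenumber.

Bedrossian, Coti Zelati, Punshon-Smith and Weber \cite{BCPW} derive the dual cascade laws for the Navier--Stokes equations under hypotheses on where the dissipation takes place. Theorem \ref{thm:main}(b) proves a statement of that kind for \eqref{eq:NS}. Bessel-function formulas for $S_3$ appear in \cite{XB}.

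Elgindi, Hu and \v Sver\'ak \cite{EHS} removed the viscosity from finitely many modes on the torus, classified the Euler solutions with finitely many modes, and treated the unforced problem. They raised the question of invariant measures under random forcing, and suggested that the lowest modes should be selected. Our Lemma \ref{lem:alg}(a) is their classification, adapted to the box. Bedrossian and Liss \cite{BL} constructed stationary measures for partially damped systems in finite dimensions, including Galerkin--Navier--Stokes with a four-dimensional undamped space; see also \cite{BBCL}. From \cite{BL} we take the idea of bounding the time-averaged dissipation from below at high energy.

Like Bedrossian, Blumenthal and Punshon-Smith \cite{BBP}, we turn the transverse instability of an invariant set into a drift condition. There, and in the related works \cite{CH,FS,HS}, transverse instability is used to find stationary measures off a set that is invariant for the stochastic equation. In particular, Hairer and Stacy \cite{HS} treat the two-dimensional Navier--Stokes equations with degenerate forcing. In our problem the noise leaves no set invariant, and the unstable sets appear only at infinite amplitude.

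That dissipation destabilizes a saddle point of a conserved quantity is a classical principle of Thomson, Tait and Chetaev; see \cite{BKMR}, and \cite{MW} for the related selective decay of unforced flows. Energy--Casimir functionals are due to Arnold \cite{AK}.

\section{Preliminaries and outline of the proof}\label{sec:outline}

\subsection{Setup and notation}

We extend functions on $\cO$ to the torus $\T=\R^2/(2\ell_1\mathbb Z\times2\ell_2\mathbb Z)$ so that they are odd in each variable. Let $H^s$ be the Sobolev space of such functions, with $\|f\|_s^2=\sum\lambda_k^s|f^k|^2$, and let $H=H^0$. A \emph{sine polynomial} is a finite combination of the $e_k$. Set
\[
G=(-\Delta)^{-1},\quad \{f,g\}=\partial_1f\,\partial_2g-\partial_2f\,\partial_1g,\quad B(f,g)=\{Gf,g\},\quad A=-\nu\Delta\Pi^\perp+\alpha\Gamma .
\]
With $W=\sum\sigma_ke_kW^k$, equation \eqref{eq:NS} reads $\mathrm d\omega=(B(\omega,\omega)-A\omega)\dd t+\mathrm dW$. Sobolev embedding gives
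\begin{equation}\label{eq:B}
\|B(f,g)\|_{-2}\le C\|f\|\,\|g\|,\qquad \|B(f,g)\|\le C\|f\|_1\|g\|_1 .
\end{equation}
We always take $\alpha\le1$. Constants $c,C>0$ may depend on $\cO,N,\nu,\Gamma,(\sigma_k)$, but never on $\alpha$. Further dependence is shown by subscripts.

The operator $A+\nu\Delta$ is bounded, so the standard theory \cite[Chapter 2]{KS} applies. For $\omega_0\in H$ there is a unique solution in $C([0,\infty);H)\cap L^2_{\rm loc}([0,\infty);H^1)$, and the solutions define a Feller semigroup $P_t$ on $H$. We write
\[
\cL\Phi=\ip{\nabla\Phi}{B(\omega,\omega)-A\omega}+\tfrac12\sum_k\sigma_k^2\,\partial_k^2\Phi ,
\]
where $\partial_k$ is the derivative in the direction $e_k$. We apply It\^o's formula to linear and quadratic forms, and to $\int_\cO F(\omega)$ with $F$ smooth and even and $F''$ bounded. The last case follows by applying the formula to $\Pi_n\omega_t$ and letting $n\to\infty$, since $F'(\Pi_n\omega)\to F'(\omega)$ in $L^2_tH^1$.

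Define
\[
Z=\|\omega\|^2,\qquad \cD=\ip{A\omega}{\omega},\qquad \cI_t=\int_0^t\cD(\omega_s)\dd s,\qquad \tilde Z_t=Z_t+2\cI_t .
\]
Then $\tilde Z_t=Z_0+2\eta t+\mathcal M_t$, where $\mathcal M$ is a martingale with $\mathrm d\langle\mathcal M\rangle_t\le8\eta Z_t\dd t$. By It\^o's formula and induction on $n$,
\begin{equation}\label{eq:mom}
\E\mathcal M_t^2\le Ct(Z_0+t),\qquad \E\tilde Z_t^{\,n}\le Z_0^n+C_nt(Z_0+t)^{n-1}.
\end{equation}

To measure the distance from the gravest mode, take $\bar\lambda\in(\lambda_1,\frac12(\lambda_1+\lambda_2)]$ and put
\[
V=Z-\bar\lambda\|\omega\|_{-1}^2=\sum_k(1-\bar\lambda/\lambda_k)|\omega^k|^2 .
\]
The set $\{V<0\}$ is a cone around $\R e_1$, which narrows as $\bar\lambda\downarrow\lambda_1$. The weights are bounded, and they are bounded below by a positive constant for $k\ge2$. Hence, uniformly in $\bar\lambda$,
\begin{equation}\label{eq:V}
cZ-C|\omega^1|^2\le V\le Z,\qquad |\cL V|\le C(1+\cD),\qquad \cL V\le-c\cD+C(1+\alpha Z).
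\end{equation}
The martingale part of $V(\omega_t)$ also satisfies the first bound in \eqref{eq:mom}.

\subsection{Dissipation away from the gravest mode}

The main estimate says that, at high amplitude and outside the cone, the mean dissipation exceeds any prescribed rate. It is uniform in $\alpha$.

\begin{proposition}\label{prop:coer}
There are $\alpha_0\in(0,1]$ and $C_0$ with the following property. For every $\bar\lambda$ as above and every $M\ge1$, there are $T\ge2$ and $R_0$ such that
\[
\E\,\cI_T\ge MT
\]
whenever $0\le\alpha\le\alpha_0$, $\|\omega_0\|\ge R_0$, and either $V(\omega_0)\ge0$ or $\alpha Z_0\ge C_0M$.
\end{proposition}

It rests on the following instability estimate for nearly steady data.

\begin{proposition}\label{prop:instab}
There is $\alpha_0\in(0,1]$ such that for each $K\ge1$ there are $c_K,C_K>0$ with the following property. Let $T\ge1$ and $0\le\alpha\le\alpha_0$. Put $x=\Pi\omega_0$ and $R=\|x\|$, and suppose that
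\begin{equation}\label{eq:good}
\cD(\omega_0)\le K,\qquad \|B(x,x)\|\le KR,\qquad |x^1|\le R/2 .
\end{equation}
If $R$ exceeds a threshold depending on $K$ and $T$, then $\E\,\cI_T\ge c_Ke^{c_KT}-C_KT$.
\end{proposition}

\subsection{Drift conditions and their consequences}

We now assume Proposition \ref{prop:coer} and prove the results of Section \ref{sec:intro}.

\begin{lemma}\label{lem:drift1}
For each integer $n\ge1$ there are $T$ and $C_n$ such that, for $0<\alpha\le\alpha_0$,
\[
P_TZ^{n+1}\le Z^{n+1}-TZ^n+C_nT\alpha^{-n}.
\]
\end{lemma}

\begin{proof}
Fix $\bar\lambda$. Take $T$ and $R_0$ from Proposition \ref{prop:coer}, for an $M$ to be chosen in terms of $n$. Suppose first that $Z_0\ge Z_*:=R_0^2+T+C_0M/\alpha$. We have
\[
Z_T^{n+1}\le\tilde Z_T^{\,n}Z_T=\tilde Z_T^{\,n+1}-2\cI_T\tilde Z_T^{\,n}.
\]
By \eqref{eq:mom}, the event $\{\tilde Z_T<Z_0/2\}$ has probability at most $CT/Z_0$. On this event $\cI_T\le Z_0/4$. Therefore $\E[\cI_T\tilde Z_T^{\,n}]\ge(Z_0/2)^n(M-C)T$. For $M$ large, \eqref{eq:mom} now gives $\E Z_T^{n+1}\le Z_0^{n+1}-TZ_0^n$. If $Z_0<Z_*$, the claim follows from \eqref{eq:mom}, because $Z_*\le C_n/\alpha$.
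\end{proof}

\begin{lemma}\label{lem:drift2}
There are $c,C,C_*$, independent of $M$ and $\bar\lambda$, such that $\mathcal V=V_+^2+C_*Z^2$ satisfies
\[
P_T\mathcal V\le\mathcal V-cMT\,V_++CT(Z+\alpha Z^2)+C_{M,\bar\lambda}
\]
for $0\le\alpha\le\alpha_0$, where $T$ is given by Proposition \ref{prop:coer}.
\end{lemma}

\begin{proof}
Write $v=V(\omega_0)$ and $h=V(\omega_T)-v$. Then $V_+^2(\omega_T)\le v_+^2+2v_+h+h^2$. By \eqref{eq:mom} and \eqref{eq:V}, for a suitable $C_*$,
\[
\E h\le-c\,\E\cI_T+CT(1+\alpha Z_0+\alpha T),\qquad \E h^2\le4C_*\E\cI_T^2+CT(Z_0+T).
\]
Proposition \ref{prop:coer} and $v_+\le Z_0$ give $v_+\E\cI_T\ge MT(v_+-R_0^2)$. Also
\[
\E Z_T^2+4\E\cI_T^2\le\E\tilde Z_T^2\le Z_0^2+CT(Z_0+T).
\]
Combine these bounds, using $v_+\le Z_0$ and $TZ_0\le Z_0^2+T^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(a) Iterating Lemma \ref{lem:drift1} gives
\begin{equation}\label{eq:ces}
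\frac1m\sum_{i<m}P_{iT}Z^n\le\frac{Z^{n+1}}{mT}+C_n\alpha^{-n}.
\end{equation}
Take $n=1$ and $\omega_0=0$. By \eqref{eq:ces} and \eqref{eq:mom}, the time averages of $\E Z$ and $\E\cD$ are bounded. Since $\|\omega\|_1^2\le\lambda_NZ+\cD/\nu$, the averaged laws are tight in $H$. The Krylov--Bogoliubov theorem then gives a stationary measure.

If $\mu_\alpha$ is any stationary measure and $a>0$, then $\int\min(Z^n,a)\dd\mu_\alpha$ is at most the integral of the minimum of $a$ and the right side of \eqref{eq:ces}. Letting $m\to\infty$ and then $a\to\infty$ gives the moment bound.

(b) Let $U=Z-\lambda_1\|\omega\|_{-1}^2$, so that
\begin{equation}\label{eq:U}
c\|\omega-\omega^1e_1\|^2\le U\le V_++(\bar\lambda/\lambda_1-1)Z .
\end{equation}
Integrate Lemma \ref{lem:drift2} against $\mu_\alpha$ and use (a). This gives $\limsup_{\alpha\to0}\alpha\int V_+\dd\mu_\alpha\le C/M$. Letting $M\to\infty$ and then $\bar\lambda\downarrow\lambda_1$, we obtain $\alpha\int U\dd\mu_\alpha\to0$.

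Let $d_k=\lambda_k^{-1}\ip{Ae_k}{e_k}\int|\omega^k|^2\dd\mu_\alpha$ be the mean energy dissipation in mode $k$. Thus $d_1=2\alpha\int E_1\dd\mu_\alpha$. It\^o's formula gives $\sum d_k=\varepsilon$ and $\sum\lambda_kd_k=\eta$. Hence $d_1\le\varepsilon$, and
\[
\sum_{k\le N}(\lambda_{N+1}-\lambda_k)d_k\ge\lambda_{N+1}\varepsilon-\eta=(\lambda_{N+1}-\lambda_1)\underline\varepsilon .
\]
We have just shown that $d_k\to0$ for $2\le k\le N$. So $\liminf d_1\ge\underline\varepsilon$.

(c) Iterate Lemma \ref{lem:drift2} with $\alpha=0$, and use $\E Z_t\le Z_0+2\eta t$. As $t\to\infty$,
\[
MT\sum_{iT\le t}\E V_+(\omega_{iT})\le Ct^2+O(t).
\]
Given $\theta\in(0,1)$, there is thus a time $s\in[(1-\theta)t,t]$ with $\E V_+(\omega_s)\le Ct/(\theta M)+O(1)$. Since $\cL U\le2\eta$, inequality \eqref{eq:U} at time $s$ yields
\[
\limsup_{t\to\infty}\frac1t\E U(\omega_t)\le2\eta\theta+\frac C{\theta M}+2\eta(\bar\lambda/\lambda_1-1).
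\]
The right side can be made arbitrarily small, which proves the first claim.

The upper bound on $E_1$ follows from $\cL\|\omega\|_{-1}^2\le2\varepsilon$. For the lower bound, the functional $\lambda_{N+1}\|\omega\|_{-1}^2-Z$ has drift at least $2(\lambda_{N+1}\varepsilon-\eta)$, and it equals $2(\lambda_{N+1}-\lambda_1)E_1+O(U)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flux}]
Write $B^k=\ip{B(\omega,\omega)}{e_k}$. By \eqref{eq:B}, $\sum_k\lambda_k^{-1}|\omega^kB^k|\le C\|\omega\|^3$, which is integrable. Stationarity of $|\omega^k|^2$ gives $\lambda_k^{-1}\int\omega^kB^k\dd\mu_\alpha=d_k-\varepsilon_k$. Hence
\[
\Phi_E(n)=\sum_{k\le n}(\varepsilon_k-d_k),\qquad \Phi_Z(n)=\sum_{k\le n}\lambda_k(\varepsilon_k-d_k).
\]
Let a bar denote the average over $\T$, and put $u'=u(\cdot+h)$. Integration by parts gives the K\'arm\'an--Howarth--Monin identity
\[
\Div_h\overline{|\delta_hu|^2\delta_hu}
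=-2\,\overline{(u\cdot\nabla u)\cdot u'+(u'\cdot\nabla u')\cdot u}
=\frac4{|\cO|}\sum_k\frac{\omega^kB^k}{\lambda_k}\cos(p_1^kh_1)\cos(p_2^kh_2),
\]
where $e_k$ is proportional to $\sin(p^k_1x_1)\sin(p^k_2x_2)$. Integrating over $|h|<r$ and over $\mu_\alpha$, we find
\[
S_3(r)=\frac{2r}{|\cO|}\sum_k(d_k-\varepsilon_k)\mathcal J(r\sqrt{\lambda_k}).
\]
All three expressions are continuous functions of $(d_k)\in\ell^1$. The $\ell^1$ distance from $(d_k)$ to $(\varepsilon,0,0,\dots)$ is $2(\varepsilon-d_1)$. By Theorem \ref{thm:main}(b), this vanishes in the stated limit.
\end{proof}

\subsection{Agenda for the rest of the paper}

Two things remain. Section \ref{sec:steady} derives Proposition \ref{prop:coer} from Proposition \ref{prop:instab}, and finds an exact steady flow near any datum satisfying \eqref{eq:good}. Sections \ref{sec:instab} and \ref{sec:lyap} then prove Proposition \ref{prop:instab}.

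\section{Reduction to a steady Euler flow}\label{sec:steady}

\subsection{Observability from the viscous modes}

Let $e=\pm e_j$ with $j\le N$, and write $\lambda=\lambda_j$. Let $\Pi_-=\Pi_{j-1}$ be the projection onto the modes below $e$. Set
\[
Q=1-\lambda G,\qquad Lh=B(e,h)+B(h,e)=\lambda^{-1}\{e,Qh\}.
\]
The next lemma is proved in Appendix \ref{app:alg}.

\begin{lemma}\label{lem:alg}\
\begin{itemize}
\item[(a)] A solution of $\dot\xi=B(\xi,\xi)$ on a time interval, with values in $X$, is constant and lies on one of the lines $\R e_j$.
\item[(b)] If $f$ is a sine polynomial and $\{e,f\}=0$, then $f=P(e)$ for an odd polynomial $P$.
\item[(c)] If $L^nh\in X$ for all $n\ge0$, then $Qh=P(e)$ for an odd polynomial $P$, and $\Pi_-h=0$.
\end{itemize}
\end{lemma}

Part (c) says that the viscous modes detect the modes below $e$. We use it in the following form, which is the Luenberger observer of control theory.

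\begin{lemma}\label{lem:obs}
There is a quadratic form $\cB\ge0$, depending on finitely many modes, such that
\[
\ip{\nabla\cB(z)}{Lz}\le-\|\Pi_-z\|^2+C_1\|\Pi^\perp z\|_1^2\qquad\text{for all }z\in H^1 .
\]
\end{lemma}

\begin{proof}
Choose $n$ such that $X+LX\subset\Pi_nH$. Let $L_1=\Pi L|_X$ and $L_2=\Pi^\perp L|_X$, and put $\mathcal N=\bigcap_{m\ge0}\ker(L_2L_1^m)$. Lemma \ref{lem:alg}(c) applies to every $h\in\mathcal N$, so $\Pi_-$ vanishes on $\mathcal N$.

The pair induced by $(L_1,L_2)$ on $X/\mathcal N$ is observable. By the pole-shifting theorem \cite[Chapters 5 and 7]{Son}, there is a linear map $\mathsf K:(\Pi_n-\Pi)H\to X/\mathcal N$ such that all eigenvalues of $\mathsf S=L_1-\mathsf KL_2$ on $X/\mathcal N$ have negative real part. Choose an inner product on $X/\mathcal N$ with $(\mathsf Sv,v)\le-c|v|^2$, and set
\[
\Theta z=[\Pi z]-\mathsf K(\Pi_n-\Pi)z ,
\]
where $[\,\cdot\,]$ denotes the class modulo $\mathcal N$. We have $\Theta Lz=\mathsf S\Theta z$ for $z\in X$. Since $\Theta L$ is bounded on $H$, it follows that $|\Theta Lz-\mathsf S\Theta z|\le C\|\Pi^\perp z\|$ for all $z$. Also $\|\Pi_-z\|\le C|\Theta z|+C\|\Pi^\perp z\|$. So a large multiple of $|\Theta z|^2$ has the required property.
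\end{proof}

There are finitely many choices of $e$, and we use the same $C_1$ for all of them. Next we show that an approximate Euler solution in $X$ is steady to the same accuracy.

\begin{lemma}\label{lem:nonlin}
Let $\xi:[0,1]\to X$ be continuous, with $\|\xi_0\|\ge\frac12$ and $\sup_s\|\xi_s\|\le2$. Put
\[
\rho_s=\xi_s-\xi_0-\int_0^sB(\xi_r,\xi_r)\dd r .
\]
Then $\|B(\xi_0,\xi_0)\|\le C\int_0^1\|\rho_s\|\dd s$.
\end{lemma}

\begin{proof}
All vectors in this proof lie in a fixed finite-dimensional space. If the claim fails, there are paths $\xi^{(n)}$ with $b_n=\|B(\xi^{(n)}_0,\xi^{(n)}_0)\|>0$ and $\rho^{(n)}/b_n\to0$ in $L^1$. The $b_n$ are bounded, so $\rho^{(n)}\to0$ in $L^1$ as well.

The paths $\xi^{(n)}-\rho^{(n)}$ are uniformly Lipschitz. Along a subsequence they converge uniformly to an Euler solution with values in $X$. By Lemma \ref{lem:alg}(a), this solution is a constant $ae$ with $a\ge\frac12$. Thus $\xi^{(n)}_0\to ae$, and $\xi^{(n)}\to ae$ in $L^1$. We may also assume that $w_n=B(\xi^{(n)}_0,\xi^{(n)}_0)/b_n$ converges to a unit vector $w$.

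Let $v^{(n)}_s=b_n^{-1}\int_0^sB(\xi^{(n)}_r,\xi^{(n)}_r)\dd r$. Then $v^{(n)}+\rho^{(n)}/b_n=(\xi^{(n)}-\xi^{(n)}_0)/b_n$ takes values in $X$, and
\[
\dot v^{(n)}=w_n+L^{(n)}_s\,\Pi\big(v^{(n)}+\rho^{(n)}/b_n\big).
\]
Here $L^{(n)}_s$ is the linearization of $B$ at $\frac12(\xi^{(n)}_s+\xi^{(n)}_0)$. On $X$, these operators are uniformly bounded and converge to $aL$ in $L^1$. By Gr\"onwall's inequality, $v^{(n)}$ converges uniformly to a path $v$ in $X$ with $\dot v=w+aLv$ and $v_0=0$. The derivatives of $v$ at $0$ are the vectors $(aL)^mw$, so these all lie in $X$. Lemma \ref{lem:alg}(c) gives $Qw=P(e)$ and $\Pi_-w=0$.

On the other hand, $\ip{B(\xi,\xi)}{p(\xi)}=0$ for every $\xi\in X$ and every odd polynomial $p$. In the limit, $w$ is orthogonal to all odd polynomials in $e$. Hence $\ip we=0$ and $\ip w{Qw}=0$. Since $Q$ is positive definite on the modes above $e$, we get $w=0$, a contradiction.
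\end{proof}

\subsection{Proof of Proposition \ref{prop:coer}}

We assume Proposition \ref{prop:instab}. Let $K=C'M$, where $C'\ge16$ is a constant fixed below, and choose $T\ge2$ with
\begin{equation}\label{eq:T}
c_Ke^{c_KT/2}-C_KT/2>2MT .
\end{equation}
Suppose that $\E\cI_T<MT$ and that $R=\|\omega_0\|$ is large. Let $\mathcal E$ be the event that $Z$ and $V$ stay within $R^{3/2}$ of their initial values on $[0,T]$. By \eqref{eq:mom}, \eqref{eq:V} and Doob's inequality, $\PP(\mathcal E^c)\le C_{M,T}R^{-1/2}$.

Suppose first that $V(\omega_0)<0$, so that $\alpha R^2\ge C_0M$. On $\mathcal E$, the first bound in \eqref{eq:V} gives $|\omega^1_t|^2\ge cR^2$ for $t\le T$. Hence $\E\cI_T\ge c\alpha R^2T\ge cC_0MT$. This is a contradiction for $C_0=1/c$.

Now let $V(\omega_0)\ge0$. By averaging, there is a deterministic $t_0\in[0,T/2]$ such that
\[
\cD(\omega_{t_0})+R\int_{t_0}^{t_0+1/R}\cD(\omega_t)\dd t
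\]
has expectation at most $4M$. For large $R$, the following three things hold together with probability at least $\frac12$: this quantity is at most $16M$, the event $\mathcal E$ occurs, and $\|W_t-W_{t_0}\|\le1$ on $[t_0,t_0+1/R]$. We work on this event.

Write $x_t=\Pi\omega_t$ and $y_t=\Pi^\perp\omega_t$, and note that $\|y\|^2\le C\cD$. For large $R$, Lemma \ref{lem:nonlin} applies to $\xi_s=x_{t_0+s/R}/R$. Choose $n$ with $X+B(X,X)\subset\Pi_nH$. With $t=t_0+s/R$, the equation gives
\[
R\rho_s=-\Pi_n(y_t-y_{t_0})+\int_{t_0}^t\Pi_n\big[B(\omega,\omega)-B(x,x)-A\omega\big]\dd t'+\Pi_n(W_t-W_{t_0}).
\]
By \eqref{eq:B}, the integrand has norm at most $CR(1+\|y\|)$. Thus $R\int_0^1\|\rho_s\|\dd s\le C\sqrt M$. For a suitable $C'$, independent of $M$ and $T$, Lemma \ref{lem:nonlin} yields $\|B(x_{t_0},x_{t_0})\|\le K\|x_{t_0}\|$.

By Lemma \ref{lem:alg}(a) and compactness, $\omega_{t_0}/R$ is then within $o(1)$ of some $\pm e_j$ as $R\to\infty$. Since $V(\omega_{t_0})\ge-R^{3/2}$ and $V(e_1)<0$, we have $j\ge2$. So $\omega_{t_0}$ satisfies \eqref{eq:good}, with $\|x_{t_0}\|\ge R/2$, with probability at least $\frac12$. The Markov property, Proposition \ref{prop:instab} and \eqref{eq:T} give $\E\cI_T>MT$, a contradiction. \qed

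\subsection{A nearby steady flow}

The bounds \eqref{eq:good} need not place $x$ within bounded distance of a line $\R e_j$. They do place it within bounded distance of some steady flow.

\begin{lemma}\label{lem:steady}
There is an integer $q\ge1$ with the following property. Let $K\ge1$, and let $x\in X$ satisfy $\|x\|=R$ and $\|B(x,x)\|\le KR$, with $K/R$ sufficiently small. Then there are $e=\pm e_j$ with $j\le N$, a function $\xi_*\in H^4$, and a smooth odd $f:\R\to\R$ such that
\[
f(\xi_*)=\lambda G\xi_*,\qquad \|R\xi_*-x\|_4\le CK,\qquad \|\xi_*-e\|_4+\|f'-1\|_{C^2(\R)}\le C(K/R)^{1/q}.
\]
\end{lemma}

\begin{proof}
We use the \L ojasiewicz inequality \cite[Corollary 2.6.7]{BCR}. If $\varphi_1,\varphi_2$ are continuous semialgebraic functions on a compact semialgebraic set, and $\varphi_1$ vanishes wherever $\varphi_2$ does, then $|\varphi_1|^q\le C|\varphi_2|$ for some integer $q\ge1$. By Lemma \ref{lem:alg}(a), the zeros of $B(\xi,\xi)$ on the unit sphere of $X$ are the points $\pm e_j$. Put $\xi=x/R$ and $\theta=(K/R)^{1/q}$. Then $\|B(\xi,\xi)\|\le\theta^q$, and so $\|\xi-e\|\le C\theta$ for some $e=\pm e_j$.

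We claim that for $n=0,\dots,q-1$ there is an odd polynomial $P_n$, with bounded degree and coefficients of size $O(\theta)$, such that
\[
r_n=Q\xi+P_n(\xi)\quad\text{satisfies}\quad\|r_n\|\le C\theta^{n+1}.
\]
Since $Qe=0$, we can take $P_0=0$. Suppose that $P_n$ is given and $n+2\le q$. The function $r_n$ lies in a fixed finite-dimensional space $X_n$ of sine polynomials, and $\{\xi,r_n\}=\{\xi,Q\xi\}=\lambda B(\xi,\xi)$. Hence
\[
\|\{e,r_n\}\|\le C\theta^q+C\theta\|r_n\|\le C\theta^{n+2}.
\]
Project $r_n$ orthogonally onto the kernel of $\{e,\cdot\}$ in $X_n$. By Lemma \ref{lem:alg}(b), the projection is $p(e)$ for an odd polynomial $p$ of bounded degree. Its coefficients are $O(\theta^{n+1})$, and $\|r_n-p(e)\|\le C\theta^{n+2}$. Also $\|p(\xi)-p(e)\|\le C\theta^{n+2}$. So $P_{n+1}=P_n-p$ works, and the claim follows.

Put $P=P_{q-1}$. Since $H^4(\T)$ is an algebra,
\[
\Phi(v,t)=Q(\xi+v)+P(\xi+v)+t(\xi+v)
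\]
is a polynomial map from $(H^4\cap e^\perp)\times\R$ to $H^4$. We have $\|\Phi(0,0)\|_4\le C\theta^q$. On the unit ball, $D\Phi(v,t)$ is within $C(\theta+\|v\|_4+|t|)$ of the isomorphism $(v',t')\mapsto Qv'+t'e$. For small $\theta$, the contraction principle gives a zero of $\Phi$ with $\|v\|_4+|t|\le C\theta^q$.

Set $\xi_*=\xi+v$ and $f(s)=s+\chi(s)(P(s)+ts)$. Here $\chi\in C_c^\infty(\R)$ is a fixed even function equal to $1$ for $|s|\le\|e\|_{L^\infty}+1$.
\end{proof}

\section{Transverse instability of the steady flow}\label{sec:instab}

\subsection{Preliminaries}

In this section and the next, $\omega_0$ satisfies \eqref{eq:good} and $R$ is large in terms of $K$. Take $e,\xi_*,f$ from Lemma \ref{lem:steady}. Since $|x^1|\le R/2$, we have $j\ge2$. Put
\[
\delta=(K/R)^{1/q}+R^{-1/4},
\]
which tends to $0$ as $R\to\infty$. No constant below depends on $R$.

The function $\omega_*=R\xi_*$ satisfies $B(\omega_*,\omega_*)=0$. So $z=\omega-\omega_*$ solves
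\begin{equation}\label{eq:z}
\mathrm dz=\big(RL_*z+B(z,z)-Az-A\omega_*\big)\dd t+\mathrm dW,\qquad L_*z=B(\xi_*,z)+B(z,\xi_*).
\end{equation}
Both $\|\Pi^\perp\omega_0\|^2$ and $\|Ax\|^2$ are at most $C\cD(\omega_0)$. Lemma \ref{lem:steady} therefore gives
\begin{equation}\label{eq:z0}
\|z_0\|+\|A\omega_*\|+\|\Pi^\perp\omega_*\|_1\le C_K .
\end{equation}
Let $\mathsf m=f'(\xi_*)$. This function is even in each variable, and $\|\mathsf m-1\|_{C^2}\le C\delta$. Define
\[
J_*=\lambda^{-1}\{\xi_*,\cdot\},\qquad Q_*z=\mathsf mz-\lambda Gz+\ip{\xi_*}z\xi_*,\qquad Q_0z=Qz+\ip ez\,e .
\]
The operator $J_*$ is antisymmetric and $Q_*$ is symmetric. From $f(\xi_*)=\lambda G\xi_*$ and $J_*\xi_*=0$ we get $L_*=J_*Q_*$. The operator $Q_0$ is diagonal and boundedly invertible. It is negative on $\Pi_-H$ and positive on the orthogonal complement. Finally, $\|Q_*-Q_0\|_{H\to H}\le C\delta$.

\subsection{A decreasing energy--Casimir functional}

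Let $F'=f$, and put $\vartheta=(\|\omega\|^2-\|\omega_*\|^2)/(2R)=\ip{\xi_*}z+\|z\|^2/(2R)$. Define
\[
\cH_0=R^2\int_\cO\big(F(\omega/R)-F(\xi_*)\big)-\frac\lambda2\big(\|\omega\|_{-1}^2-\|\omega_*\|_{-1}^2\big)+\frac{\vartheta^2}2 .
\]
This is built from invariants of the Euler equation, so $\ip{\nabla\cH_0}{B(\omega,\omega)}=0$ for $\omega\in H^1$. We now fix
\[
c_0=\nu\Big(1-\frac{\lambda_N}{\lambda_{N+1}}\Big),\qquad \epsilon_0=\frac{c_0}{2C_1},\qquad \alpha_0=\min\Big\{1,\frac{\epsilon_0\lambda_1}{2\lambda_N\|\Gamma\|}\Big\},
\]
and, with $\cB$ from Lemma \ref{lem:obs}, we set
\[
\cH=\cH_0+\epsilon_0R^{-1}\cB(z).
\]

\begin{lemma}\label{lem:H}
There is $c_1>0$, independent of $K$, such that for $\alpha\le\alpha_0$ and all $z\in H^1$ with $\|z\|\le R^{3/4}$,
\begin{gather}
\|\nabla\cH-Q_0z\|\le C\delta\|z\|,\qquad |\cH|\le C\|z\|^2,\label{eq:H1}\\
\|z\|_1^2\le C\big(\|\Pi^\perp z\|_1^2+\|\Pi_-z\|^2+\cH_+\big),\label{eq:H2}\\
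\cL(R^{-1}\cB)\le-\|\Pi_-z\|^2+C_1\|\Pi^\perp z\|_1^2+C\delta\|z\|^2+C_K,\label{eq:H3}\\
\cL\cH\le-4c_1\|z\|_1^2+C\cH_++C_K.\label{eq:H4}
\end{gather}
\end{lemma}

\begin{proof}
Using $f(\xi_*)=\lambda G\xi_*$, we find
\[
\nabla\cH_0-Q_0z=\Big[R\big(f(\xi_*+z/R)-f(\xi_*)\big)-z\Big]+\Big[\vartheta\,(\xi_*+z/R)-\ip ez\,e\Big].
\]
The first bracket is bounded pointwise by $C\delta|z|$. Its spatial gradient is
\[
\big(f'(\xi_*+z/R)-1\big)\nabla z+R\big(f'(\xi_*+z/R)-f'(\xi_*)\big)\nabla\xi_* ,
\]
which is bounded by $C\delta(|\nabla z|+|z|)$. In the second bracket we use $\|z\|/R\le\delta$. This gives
\begin{equation}\label{eq:grad}
\|\nabla\cH_0-Q_0z\|_s\le C\delta\|z\|_s,\qquad s=0,1 .
\end{equation}
Since $R^{-1}\le\delta$, the first bound in \eqref{eq:H1} follows. Integrating it from $z=0$ gives $|\cH-\frac12\ip{Q_0z}z|\le C\delta\|z\|^2$. This proves the second bound. It also gives $\cH\ge c\|z\|^2-C\|\Pi_-z\|^2$, and hence \eqref{eq:H2}.

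The form $\cB$ depends on finitely many modes. By \eqref{eq:B}, \eqref{eq:z} and \eqref{eq:z0},
\[
\big|\cL(R^{-1}\cB)-\ip{\nabla\cB}{Lz}\big|\le C\delta\|z\|^2+CR^{-1}\big(\|z\|^3+\|z\|^2+C_K\big).
\]
Lemma \ref{lem:obs} now gives \eqref{eq:H3}.

The second derivatives $\partial_k^2\cH_0$ are bounded uniformly in $k$, and the nonlinearity does not contribute to $\cL\cH_0$. By \eqref{eq:grad} and \eqref{eq:z0},
\[
\cL\cH_0\le-\ip{Q_0z}{Az}+C\delta\|z\|_1^2+C_K(1+\|z\|).
\]
Both $Q_0$ and $A$ are diagonal. By the choice of $c_0$ and $\alpha_0$,
\[
\ip{Q_0z}{Az}\ge c_0\|\Pi^\perp z\|_1^2-\tfrac12\epsilon_0\|\Pi_-z\|^2 .
\]
Adding $\epsilon_0$ times \eqref{eq:H3}, we obtain
\[
\cL\cH\le-\tfrac12c_0\|\Pi^\perp z\|_1^2-\tfrac12\epsilon_0\|\Pi_-z\|^2+C\delta\|z\|_1^2+C_K(1+\|z\|).
\]
For small $\delta$, \eqref{eq:H2} and Young's inequality give \eqref{eq:H4}.
\end{proof}

\subsection{An unstable eigenfunction}

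Inequality \eqref{eq:H4} gives no information when $z$ is of order one. There we use a linear coordinate on which the large term $RL_*$ can only expand or rotate. We extend $\ip\cdot\cdot$ bilinearly to complex functions.

\begin{lemma}\label{lem:eig}
There are $\Lambda\in\C$ with $\Rea\Lambda>0$, and a complex function $g\in H^2$ with $\|g\|=1$, such that:
\begin{itemize}
\item[(a)] for every $w\in\C$, the function $v=\Rea(wg)$ satisfies $\ip{Q_0^{-1}v}v\le C\delta\|v\|^2$;
\item[(b)] $\|\Pi_-g\|\ge c$;
\item[(c)] the coordinate $\zeta=\ip gz$ satisfies $|\cL\zeta-\Lambda\zeta|\le C_2\|z\|_1^2+C_K$, with $C_2$ independent of $K$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $Sv=-\nu\Div(\mathsf m^{-1}\nabla v)$, so that $\ip{Sv}v\ge c\|v\|^2$. Consider the operator
\[
\mathcal T=-Q_*(RJ_*+S)
\]
on $H$, with domain $H^2$. Since $\mathsf mSv=-\nu\Delta v+\nu\nabla\log\mathsf m\cdot\nabla v$, the operator $\mathcal T-\nu\Delta$ is bounded from $H^1$ to $H$. So $\mathcal T$ has compact resolvent and generates an analytic semigroup. For such a semigroup, exponential growth of an orbit implies that the generator has an eigenvalue with positive real part \cite[Chapter IV]{EN}.

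Along a real solution of $\dot v=\mathcal Tv$,
\begin{equation}\label{eq:inertia}
\frac{\mathrm d}{\mathrm dt}\ip{Q_*^{-1}v}v=-2\ip{Sv}v\le-c\|v\|^2\le c'\ip{Q_*^{-1}v}v
\end{equation}
for some $c'>0$. Since $j\ge2$, we have $\ip{Q_*^{-1}e_1}{e_1}<0$. By \eqref{eq:inertia}, the orbit of $e_1$ grows exponentially. Hence $\mathcal Tg=\Lambda g$ for some unit vector $g$ and some $\Lambda$ with $\Rea\Lambda>0$.

The real solution $\Rea(we^{\Lambda t}g)$ tends to $0$ as $t\to-\infty$, and the form in \eqref{eq:inertia} is nonincreasing along it. So $\ip{Q_*^{-1}v}v\le0$ for $v=\Rea(wg)$, which gives (a). For small $\delta$, part (a) implies $\|v\|\le C\|\Pi_-v\|$. Taking $w=1$ and $w=i$ gives (b).

For (c), note that $\Lambda\zeta=\ip{\mathcal Tg}z=\ip g{RL_*z-SQ_*z}$. By \eqref{eq:z},
\[
\cL\zeta-\Lambda\zeta=\ip g{(SQ_*-A)z+B(z,z)-A\omega_*}.
\]
We have $S(\mathsf mz)=-\nu\Delta z-\nu\Div(z\nabla\log\mathsf m)$. The operators $SG$ and $A+\nu\Delta$ are bounded on $H$, and $\|S\xi_*\|\le C$. Therefore $\|(SQ_*-A)z\|\le C\|z\|_1$. Now use \eqref{eq:B} and \eqref{eq:z0}.
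\end{proof}

\section{Construction of the Lyapunov function}\label{sec:lyap}

\subsection{A barrier at the steady flow}

We modify $\cH$ so that, wherever its drift may fail to be negative, the noise acts on it nondegenerately. Let $\epsilon_1=\min\{1,c_1/C_2\}$. For $\varrho\in(0,1]$, to be chosen, put
\[
\beta(\zeta)=\epsilon_1\tanh\sqrt{|\zeta|^2+\varrho^2},\qquad Y=\cH-\beta(\zeta),\qquad \cG=\tfrac12\sum_k\sigma_k^2(\partial_kY)^2 .
\]
As a function on $\C=\R^2$, $\beta$ takes values in $[0,1]$. Its gradient is a nonnegative multiple of $\zeta$, of length at most $\epsilon_1$. The Hessian of $\sqrt{|\zeta|^2+\varrho^2}$ is at least $\varrho^2(|\zeta|^2+\varrho^2)^{-3/2}$ times the identity, and $|\tanh''|\le1$. Hence
\begin{equation}\label{eq:hess}
D^2\beta\ge\big(c\varrho^{-1}\mathbf 1_{|\zeta|\le\varrho}-1\big)\mathrm{Id}.
\end{equation}
By \eqref{eq:z0} and \eqref{eq:H1}, there is $b=b(K)\ge1$, independent of $\varrho$, with $Y(z_0)\le b-1$. We work on
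\[
\mathcal U=\{z\in H:\|z\|\le R^{3/4},\ Y(z)\le b\}.
\]
On this set, $\cH\le b+1$ and
\begin{equation}\label{eq:Yup}
|Y|+\cG\le C(1+\|z\|^2).
\end{equation}

\begin{lemma}\label{lem:Y}
There are $\varrho,K',\kappa>0$, depending on $K$, such that for large $R$ and all $z\in\mathcal U\cap H^1$,
\[
-\cL Y+\kappa\,\cG\,\mathbf 1_{\|z\|_1\le K'}\ge1+2c_1\|z\|_1^2 .
\]
\end{lemma}

\begin{proof}
Since $\Rea\Lambda>0$, the drift $\Lambda\zeta$ makes a nonnegative contribution to $\cL\beta$. By Lemma \ref{lem:eig}(c), the rest of the drift contributes at least $-c_1\|z\|_1^2-C_K$. By Lemma \ref{lem:eig}(b), $c\le\sum_k\sigma_k^2|g^k|^2\le C$. Together with \eqref{eq:hess} and \eqref{eq:H4}, this gives
\[
\cL Y\le-3c_1\|z\|_1^2+C_3-c_2\varrho^{-1}\mathbf 1_{|\zeta|\le\varrho}\qquad\text{on }\mathcal U\cap H^1,
\]
where $c_2$ and $C_3=C_3(K)$ do not depend on $\varrho$. Choose
\[
\varrho=\min\Big\{1,\frac{c_2}{C_3+1}\Big\},\qquad K'=\Big(\frac{C_3+1}{c_1}\Big)^{1/2}.
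\]
The claim then holds whenever $|\zeta|\le\varrho$ or $\|z\|_1>K'$. In the remaining case it suffices to prove $\cG\ge c_K$, since we can then take $\kappa=(C_3+1)/c_K$.

So let $|\zeta|>\varrho$ and $\|z\|_1\le K'$. Put $v=\Rea(\bar\zeta g)/|\zeta|$. Then $\|v\|\le1$, $\ip vz=|\zeta|$, and $\nabla Y=\nabla\cH-sv$ for some $s\in[0,1]$. Choose $n=n(K)\ge N$ with $K'\lambda_{n+1}^{-1/2}\le\varrho/4$, and let $h=Q_0^{-1}\Pi_nv$. Since $Q_0$ is positive on the modes above $n$, Lemma \ref{lem:eig}(a) gives
\[
\ip vh\le\ip{Q_0^{-1}v}v\le C\delta .
\]
By \eqref{eq:H1}, for large $R$,
\[
\ip{\nabla Y}h\ge\ip z{\Pi_nv}-C\delta(1+K')\ge|\zeta|-\frac\varrho4-C\delta(1+K')\ge\frac\varrho2 .
\]
As $h\in\Pi_nH$ and $\|h\|\le C$, we get $\|\Pi_n\nabla Y\|\ge c\varrho$. Since $\sigma_1,\dots,\sigma_n$ are nonzero, $\cG\ge c_K$.
\end{proof}

We now compose $Y$ with a function that is exponential on a bounded range, as in Hopf's lemma, and grows slowly at $-\infty$.

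\begin{lemma}\label{lem:Psi}
There is a $C^2$ function $\phi:(-\infty,b]\to[0,\infty)$, depending on $K$, with $\phi(b)=0$, such that $\Psi=\phi(Y)$ satisfies
\[
\Psi(z_0)\ge1,\qquad \Psi\le C_K(1+\|z\|)^{1/2}\ \text{ on }\mathcal U,\qquad \cL\Psi\ge c_K\Psi\ \text{ on }\mathcal U\cap H^1 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:Yup}, we can choose $b'=b'(K)\ge1$ so large that, on $\mathcal U\cap H^1$, the inequality $Y<-b'$ implies $\|z\|_1>K'$, and $\cG/b'\le\frac12+c_1\|z\|_1^2$. Take a continuous function $\mathsf k\ge-1/b'$ with
\[
\mathsf k(y)=\kappa\quad\text{for }-b'\le y\le b,\qquad \mathsf k(y)=-\frac3{4|y|}\quad\text{for }y\le-2b' .
\]
Define $\phi$ by $\phi(b)=0$ and $\phi'(y)=-\exp\int_y^b\mathsf k$. Then $\phi''=\mathsf k|\phi'|$ and $\phi(b-1)\ge1$. For $y\le-2b'$, $|\phi'(y)|$ is a constant multiple of $|y|^{-3/4}$. Hence
\[
\phi(y)\le C_K(1+|y|)^{1/4},\qquad \phi(y)\le C_K(1+|y|)\,|\phi'(y)| .
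\]
The first two claims follow, using \eqref{eq:Yup}. For the third, apply Lemma \ref{lem:Y} separately on $\{Y\ge-b'\}$ and on $\{Y<-b'\}$. In both cases
\[
\cL\Psi=|\phi'(Y)|\big(-\cL Y+\mathsf k(Y)\cG\big)\ge|\phi'(Y)|\big(\tfrac12+c_1\|z\|_1^2\big)\ge c_K\Psi .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:instab}}

Let $\tau$ be the first time at which $Y(z_t)=b$ or $\|z_t\|=R^{3/4}$. Set
\[
I=\E\int_0^{T\wedge\tau}\big(1+\|z_t\|_1^2\big)\dd t ,
\]
which is finite by \eqref{eq:mom}. Up to time $\tau$, all stochastic integrals below have bounded integrands.

We first bound $I$ by the dissipation. Apply It\^o's formula to $R^{-1}\cB$, and use \eqref{eq:H3} and $\cB\ge0$. This gives
\[
\E\int_0^{T\wedge\tau}\|\Pi_-z\|^2\dd t\le C_KT+C_1\E\int_0^{T\wedge\tau}\|\Pi^\perp z\|_1^2\dd t+C\delta I .
\]
By \eqref{eq:z0}, $\|\Pi^\perp z\|_1^2\le C\cD(\omega)+C_K$. Insert both bounds in \eqref{eq:H2}, use $\cH\le b+1$, and absorb the term $C\delta I$. We obtain
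\begin{equation}\label{eq:Iup}
I\le C_KT+C\,\E\cI_T .
\end{equation}

Next we bound $I$ from below. Let $\mathcal E'$ be the event that $\tau\le T$ and $\|z_\tau\|=R^{3/4}$. We have $\ip z{B(\xi_*,z)}=\ip z{B(z,z)}=0$ and $\|B(z,\xi_*)\|\le C\|z\|$. So \eqref{eq:z} gives $\cL\|z\|^2\le C_KR(1+\|z\|^2)$, and therefore
\[
\PP(\mathcal E')\le R^{-3/2}\,\E\|z_{T\wedge\tau}\|^2\le C_KR^{-1/2}(1+I).
\]
On $\mathcal E'$ we have $\Psi(z_\tau)\le C_KR^{3/8}$. On $\{\tau\le T\}\setminus\mathcal E'$ we have $\Psi(z_\tau)=0$. By Lemma \ref{lem:Psi}, $e^{-c_K(t\wedge\tau)}\Psi(z_{t\wedge\tau})$ is a submartingale. Thus, for $t\le T$,
\[
1\le\Psi(z_0)\le C_Ke^{-c_Kt}\,\E\big[(1+\|z_t\|^2)\mathbf 1_{t<\tau}\big]+C_KR^{-1/8}(1+I).
\]
Multiply by $e^{c_Kt}$ and integrate over $[0,T]$. If $R$ is so large that $Te^{c_KT}R^{-1/8}\le1$, we get $e^{c_KT}\le C_K(1+I)$. Together with \eqref{eq:Iup}, this proves Proposition \ref{prop:instab}, after adjusting $c_K$ and $C_K$. \qed

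\appendix

\section{Algebraic properties of the nonlinearity}\label{app:alg}

We prove Lemma \ref{lem:alg}. Expand sine polynomials in complex exponentials on $\T$. Their sets of frequencies avoid the axes and are invariant under a change of sign in either coordinate. By Assumption \ref{ass}, two frequencies of the same length differ only by such changes of sign.

Let $e$ be a nonzero multiple of $\sin(p_1x_1)\sin(p_2x_2)$, with $p_1,p_2>0$, and write $p=(p_1,p_2)$. Let $f\ne0$ be a sine polynomial whose largest vertical frequency is $sp_2$. We call the terms at this height, $\varphi(x_1)e^{isp_2x_2}$, the \emph{top row} of $f$. The bracket $\{e,f\}$ has no terms above height $(s+1)p_2$. Its row at that height is a nonzero multiple of
\begin{equation}\label{eq:row}
\psi=sp_1\cos(p_1x_1)\,\varphi-\sin(p_1x_1)\,\varphi' .
\end{equation}
If $\psi\equiv0$, then $\varphi$ is a multiple of $\sin^s(p_1x_1)$ on $(0,\pi/p_1)$. Since $\varphi$ is analytic and odd, $s$ is then an odd integer, and $f$ has the same top row as a real multiple of the power $e^s$.

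\begin{proof}[Proof of Lemma \ref{lem:alg}(a)]
We follow \cite{EHS}. The solution is analytic in time. So at some time, its set of frequencies $\Sigma$ contains the frequencies present at all other times. Fix such a time. Then the frequencies of $B(\xi,\xi)=\dot\xi$ also lie in $\Sigma$. We may assume $\xi\ne0$. The convex hull of $\Sigma$ is then a polygon with $0$ in its interior.

Let $k_1,\dots,k_r$ be the points of $\Sigma$ on one edge, in order. The point $k_1+k_2$ lies outside the polygon, and it is a sum of two points of $\Sigma$ in only one way. The coefficient of $B(\xi,\xi)$ at this point is a nonzero multiple of $|k_1|^{-2}-|k_2|^{-2}$. Hence $|k_1|=|k_2|$, and likewise $|k_{r-1}|=|k_r|$. The midpoint of each pair is the point of the edge closest to $0$, so $r=2$.

Thus all vertices have the same length, and $\Sigma$ has no other points on the boundary. The vertices are therefore $(\pm p_1,\pm p_2)$ for some $p$. Let $e$ be the corresponding eigenfunction. Then $\xi=ae+\xi'$, where $a\ne0$ and the frequencies of $\xi'$ lie in the open rectangle.

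We have $\lambda B(\xi,\xi)=\{\xi,Q\xi'\}$, and $\xi$ has the same top row as $ae$. If $\xi'\ne0$, then $f=Q\xi'$ is nonzero and has $0<s<1$. By \eqref{eq:row}, $B(\xi,\xi)$ then has a nonzero row at height $(s+1)p_2$, outside the rectangle. This is impossible. So $\xi'=0$, and the solution is the steady flow $ae$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:alg}(b) and (c)]
Define the \emph{leading frequency} of a nonzero sine polynomial to be the rightmost frequency of its top row. Both of its coordinates are positive. We claim that if $f$ is not an odd polynomial in $e$, then $\{e,f\}\ne0$, and its leading frequency is not parallel to $p$. This contains (b).

Subtracting an odd power of $e$ from $f$ does not change $\{e,f\}$. As long as $\psi\equiv0$, we can lower the top row of $f$ in this way, and we never reach $f=0$. So we may assume $\psi\not\equiv0$. The top row of $\{e,f\}$ then has height $(s+1)p_2$.

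Let $rp_1$ be the largest frequency of $\varphi$. The frequencies of $\psi$ are at most $(r+1)p_1$, and the coefficient at $(r+1)p_1$ is a nonzero multiple of $s-r$. If $r\ne s$, the largest frequency of $\psi$ is $(r+1)p_1$. If $r=s$, it is smaller than $(s+1)p_1$. In neither case is it $(s+1)p_1$, which proves the claim.

For (c), suppose that $Qh$ is not an odd polynomial in $e$. By the claim, $Lh$ has a leading frequency $k$ that is not parallel to $p$. The operator $Q$ annihilates only the frequencies $(\pm p_1,\pm p_2)$, so $QLh$ also has leading frequency $k$. The coefficient of $L^2h$ at $k+p$ is a nonzero multiple of $p_1k_2-p_2k_1$. So $L^2h$ has leading frequency $k+p$, which again is not parallel to $p$. By induction, $L^{n+1}h$ has leading frequency $k+np$. This contradicts $L^nh\in X$ for all $n$.

Hence $Qh=P(e)$ for an odd polynomial $P$. The frequencies of $P(e)$ have the form $(m_1p_1,m_2p_2)$ with $m_1,m_2$ odd, so they have length at least $|p|$. Thus $\Pi_-Qh=0$, and so $\Pi_-h=0$.
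\end{proof}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{99}\small

\bibitem{AK} V. I. Arnold and B. A. Khesin, \emph{Topological Methods in Hydrodynamics}, Springer, 1998.

\bibitem{BBCL} J. Bedrossian, A. Blumenthal, K. Callis and K. Liss, Existence of stationary measures for partially damped SDEs with generic, Euler-type nonlinearities, arXiv:2407.16592.

\bibitem{BBP} J. Bedrossian, A. Blumenthal and S. Punshon-Smith, Non-uniqueness of stationary measures for stochastic systems with almost surely invariant manifolds, arXiv:2505.22903.

\bibitem{BCPW} J. Bedrossian, M. Coti Zelati, S. Punshon-Smith and F. Weber, Sufficient conditions for dual cascade flux laws in the stochastic 2d Navier--Stokes equations, \emph{Arch. Ration. Mech. Anal.} 237 (2020).

\bibitem{BL} J. Bedrossian and K. Liss, Stationary measures for stochastic differential equations with degenerate damping, arXiv:2206.02240.

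\bibitem{BKMR} A. Bloch, P. S. Krishnaprasad, J. E. Marsden and T. S. Ratiu, Dissipation induced instabilities, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 11 (1994).

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.

\bibitem{CH} M. Coti Zelati and M. Hairer, A noise-induced transition in the Lorenz system, \emph{Comm. Math. Phys.} 383 (2021).

\bibitem{EHS} T. Elgindi, W. Hu and V. \v Sver\'ak, On 2d incompressible Euler equations with partial damping, \emph{Comm. Math. Phys.} 355 (2017); arXiv:1511.02530.

\bibitem{EN} K.-J. Engel and R. Nagel, \emph{One-Parameter Semigroups for Linear Evolution Equations}, Springer, 2000.

\bibitem{FS} J. F\"oldes and D. Stacy, Stochastic persistence in infinite dimensions, arXiv:2601.19145.

\bibitem{HS} M. Hairer and D. Stacy, Asymptotics of Lyapunov exponents and phase transitions for fluids with degenerate forcing, arXiv:2607.05097.

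\bibitem{Kr} R. H. Kraichnan, Inertial ranges in two-dimensional turbulence, \emph{Phys. Fluids} 10 (1967), 1417--1423.

\bibitem{KS} S. Kuksin and A. Shirikyan, \emph{Mathematics of Two-Dimensional Turbulence}, Cambridge University Press, 2012.

\bibitem{MW} A. Majda and X. Wang, \emph{Nonlinear Dynamics and Statistical Theories for Basic Geophysical Flows}, Cambridge University Press, 2006.

\bibitem{SY} L. M. Smith and V. Yakhot, Bose condensation and small-scale structure generation in a random force driven 2D turbulence, \emph{Phys. Rev. Lett.} 71 (1993).

\bibitem{So} J. Sommeria, Experimental study of the two-dimensional inverse energy cascade in a square box, \emph{J. Fluid Mech.} 170 (1986).

\bibitem{Son} E. D. Sontag, \emph{Mathematical Control Theory}, 2nd ed., Springer, 1998.

\bibitem{SW1} A.-S. Sznitman and K. Widmayer, An effective energy-enstrophy diffusion process with a condensation bound, arXiv:2602.15810.

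\bibitem{SW2} A.-S. Sznitman and K. Widmayer, An inviscid limit to an effective energy-enstrophy diffusion process, arXiv:2602.15805.

\bibitem{Ta} E. Tadmor, Convergence of spectral methods for nonlinear conservation laws, \emph{SIAM J. Numer. Anal.} 26 (1989).

\bibitem{XB} J.-H. Xie and O. B\"uhler, Exact third-order structure functions for two-dimensional turbulence, \emph{J. Fluid Mech.} 851 (2018).

\end{thebibliography}

\end{document}
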